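\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation*}{Notation}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fN}{\mathfrak{N}}
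\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Tr}{Tr}

\title{An integral Sen theorem and $p$-adic Galois images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a lattice in a $p$-adic representation of a $p$-adic field, with Sen operator $\Theta$, and let $\fh$ be the smallest $\Z_p$-module of endomorphisms whose $\cO_{\Cp}$-span contains $\Theta$. We prove that if $T$ is potentially crystalline and $p$ exceeds an explicit bound, then the image of wild inertia is exactly $\exp(p\fh)$. For every prime and every continuous representation, we prove that $\fh$ determines the image of inertia up to an effectively bounded index. These are integral forms of Sen's description of the Lie algebra of the image, and they apply to abelian varieties of any dimension.

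We deduce an effective form of Serre's open image theorem for one-dimensional formal groups, and we extend the classification of $p$-adic images of elliptic curves in the non-split Cartan case, for large $p$, from $\Q$ to all number fields.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about a $p$-adic Galois representation is to find its image. Over a $p$-adic field there is a complete answer at the level of Lie algebras. Let $T$ be a free $\Z_p$-module of rank $n$ with a continuous Galois action, put $V=T\otimes\Q_p$, and let $\Theta\in\End(V)\otimes\Cp$ be the Sen operator. When $V$ is Hodge--Tate, $\Theta$ multiplies the summand of weight $i$ by $i$. Sen proved that the Lie algebra of the image of inertia is the smallest $\Q_p$-subspace of $\End(V)$ whose $\Cp$-span contains $\Theta$ \cite{Sen73,Sen80}.

This determines the image only up to an unknown finite index, whereas Mazur's Program B asks for the group itself. Bisatt, Furio and Lombardo \cite{BFL} recently found the group for elliptic curves over $\Q_p$ whose mod $p$ image lies in the normaliser $C_{ns}^+(p)$ of a non-split Cartan subgroup, subject to a condition on the size of $p$. They used this to exclude an exotic group of level $p^2$ over $\Q$. They also point out that they know of no bound for the index in Serre's local open image theorem \cite[Th\'eor\`eme 5]{Ser67}. We treat these questions in arbitrary dimension, over arbitrary $p$-adic fields.

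Write $\cO$ for the ring of integers of $\Cp$. We define the \emph{Sen lattice} $\fh\subseteq\End(V)$ to be the smallest $\Z_p$-submodule with $\Theta\in\fh\otimes\cO$.

\begin{theorem}[=Theorem \ref{thm:exact}]\label{intro:exact}
Suppose that $V$ has Hodge--Tate weights in $[-r,r]$, with $r\ge1$, and becomes crystalline over a field of absolute ramification index $e$. If $p>50e(n^3+r)$, then the image of wild inertia in $\GL(T)$ is
\[
\exp(p\,\fh).
\]
\end{theorem}

The full image of inertia is the semidirect product of this group with a cyclic group of order prime to $p$, which is already visible modulo $p$. The theorem applies to every $g$-dimensional abelian variety with potentially good reduction over a $p$-adic field of ramification index $e$, as soon as $p>C_g\,e$, because good reduction is acquired over the $3$-torsion field.

For small primes, and for representations that are not potentially crystalline, the statement survives with a bounded loss. No Hodge-theoretic hypothesis is needed.

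\begin{theorem}[=Theorem \ref{thm:uniform}]\label{intro:uniform}
Let $p$ be any prime, let $T$ be any continuous representation of rank $n$ of a $p$-adic field of ramification index $e$, and let $G$ be the image of inertia. There is an integer $c\le C(n^4+\log e)$, with $C$ absolute and effective, such that
\[
\exp(p^c\fh)\subseteq G\qquad\text{and}\qquad \log G\subseteq p^{-c}\fh .
\]
The set $\exp(p^c\fh)$ is a normal subgroup of $G$ of index at most $p^{3cn^2}$.
\end{theorem}

For one-dimensional formal groups these results say that the image is nearly as large as its linear span allows. Corollary \ref{cor:allp} proves this for all $p$. For large $p$ we have the following exact form.

\begin{theorem}[=Theorem \ref{thm:formal}]\label{intro:formal}
Let $\mathcal G$ be a one-dimensional formal group of height $n$ over the integers of a $p$-adic field of ramification index $e$, with $p>50e(n^3+1)$. Suppose that inertia acts irreducibly on $\mathcal G[p]$. Then the image $G$ of inertia in $\GL(T_p\mathcal G)$ has index $\gcd(e,p^n-1)$ in the unit group of the ring $\Z_p[G]\subseteq\End(T_p\mathcal G)$.
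\end{theorem}

Our global application extends \cite[Theorem 1.1]{BFL}. It puts no condition on the degree of the field.

\begin{theorem}[=Theorem \ref{thm:global}]\label{intro:global}
Let $E$ be an elliptic curve without CM over a number field having a place above $p$ of ramification index $e$, with $p>2700e$. Suppose that $\operatorname{Im}\rho_{E,p}\subseteq C_{ns}^+(p)$. Then, in a suitable basis and for some $n\geq1$, the group $\operatorname{Im}\rho_{E,p^\infty}$ consists of all the matrices that lie in $C_{ns}^+(p^n)$ modulo $p^n$ and in $\operatorname{Im}\rho_{E,p}$ modulo $p$.
\end{theorem}

\begin{remark}
Over $\Q_p$ and $\Q$, the results of \cite{BFL} reach down to $p>7$ and give the local level in terms of the $j$-invariant. We recover neither of these refinements. Nor do we address Serre's uniformity question. A solution of that question has been announced by Alp\"oge (see \cite[\S1.4]{Tur}); nothing here depends on it.
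\end{remark}

\subsection{The approach}
We avoid division polynomials and use two tools. The first is a version of the Tate--Sen descent that takes place inside the Lie lattice of the image, with the Campbell--Hausdorff product in place of matrix multiplication. Its losses are measured against that lattice, however deep the lattice lies in $\End(T)$, and they are of size $1/(p-1)$.

The second is a formula for the Sen operator of a crystalline lattice modulo $p$: it is the logarithmic derivative of the period matrix of the Breuil--Kisin module. It follows that $\Theta$ detects wild ramification in every subquotient killed by $p$. We apply this to a representation built from the Lie lattice of the image.

For Theorem \ref{intro:uniform} the second tool is unavailable. We replace it by an estimate for the growth of conductors along a filtration of the image defined by $\fh$.

\subsection{Relation to existing literature}

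\subsubsection*{Images of local Galois groups}
The theorems of Serre \cite{Ser67} and Sen \cite{Sen73,Sen80} concern Lie algebras, and Wintenberger \cite{Win} studies the algebraic monodromy group through a splitting of the Hodge filtration. Conti, Iovita and Tilouine \cite{CIT} use the Sen operator to control the Galois level of families of modular forms. The closest work on the groups themselves is \cite{BFL}, together with Studnia's study of Cartan actions on the torsion of elliptic curves over local fields \cite{Stu}. We have not found Theorems \ref{intro:exact} and \ref{intro:uniform} in the literature.

\subsubsection*{Sen's method}
Section \ref{sec:descent} adapts the method of Tate \cite{Tate} and Sen \cite{Sen80}, in the form given by Berger and Colmez \cite{BC}. The trace argument of Lemma \ref{lem:ax} and the use of abelian layers in \S\ref{sec:uniform} are modelled on \cite{Sen72,Sen73}. Our contribution there is to make the constants independent of the representation.

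\subsubsection*{Integral $p$-adic Hodge theory}
Proposition \ref{prop:modp}(ii) is a case of the integrality of the Sen operator on Breuil--Kisin modules, for which see Gao and Liu \cite{GL}. The approximation of Kisin's connection used in its proof is familiar from the monodromy condition of \cite{LLLM}. The ramification criterion in part (iii) is the additional statement that we need.

\subsection{Layout}
In \S\ref{sec:prelim} we collect facts on Sen lattices, Lie lattices and ramification. The two tools are developed in \S\ref{sec:descent} and \S\ref{sec:modp}. We prove Theorem \ref{intro:exact} in \S\ref{sec:exact} and Theorem \ref{intro:uniform} in \S\ref{sec:uniform}. The applications are in \S\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Since only inertia matters, we replace the base field by the completion of its maximal unramified extension. This does not change $\Theta$.

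\begin{notation*}
\phantom{~}

\begin{tabular}{cl}
$k,\ W,\ K_0$ & $\overline{\F}_p$, its ring of Witt vectors, and $W[1/p]$\\
$K,L,F,M$ & finite extensions of $K_0$ inside $\Cp$\\
$G_L,\ e_L$ & the absolute Galois group of $L$, and $[L:K_0]$\\
$v,\ \eps$ & the valuation with $v(p)=1$, and the number $1/(p-1)$\\
$\delta(M/L)$ & the valuation of the different of $M/L$\\
$\chi,\ K_m$ & the cyclotomic character, and $K_0(\mu_{p^m})$ for $1\le m\le\infty$\\
$\fa_\cO$ & $\fa\otimes_{\Z_p}\cO$, for a $\Z_p$-module $\fa$
\end{tabular}
\end{notation*}

\subsection{The Sen lattice}
Let $\rho:G_K\to\GL(T)$ be continuous. We recall three facts from \cite{Sen80}. The operator $\Theta$ is compatible with subrepresentations, sums, duals and tensor products. It satisfies
\begin{equation}\label{eq:equiv}
\sigma(\Theta)=\rho(\sigma)^{-1}\Theta\rho(\sigma)\qquad(\sigma\in G_K),
\end{equation}
where $\sigma$ acts on the coefficients. Finally, if $N\in\GL_n(\Cp)$ and $B\in M_n(F)$ satisfy $\rho(\sigma)\sigma(N)=N\exp(B\log\chi(\sigma))$ for all $\sigma\in G_F$, then $\Theta=NBN^{-1}$.

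\begin{definition}
The Sen lattice $\fh$ is the set of $x\in\End(V)$ such that $\lambda(x)\in\Z_p$ for every $\Q_p$-linear form $\lambda$ on $\End(V)$ with $\lambda(\Theta)\in\cO$.
\end{definition}

These forms make up an open submodule of the dual space. By duality, $\fh$ is finitely generated and $\Theta\in\fh_\cO$. For a $\Q_p$-linear map $f$ on $\End(V)$ and a finitely generated submodule $\fa$ of its target, pulling back linear forms gives
\begin{equation}\label{eq:minimal}
f(\Theta)\in\fa_\cO\iff f(\fh)\subseteq\fa .
\end{equation}
Thus the definition agrees with that of the introduction. By \eqref{eq:equiv}, $\fh$ is stable under conjugation by $\rho(G_K)$.

\subsection{Lie lattices}
By a \emph{valuation} on a finite-dimensional $\Q_p$-space we mean a function $w(\sum c_ix_i)=\min(v(c_i)+w_i)$, for some basis $(x_i)$ and real numbers $w_i$. The same formula extends $w$ to $\Cp$-coefficients, and the extension is Galois invariant. Taking a basis of a lattice $\fa$ and all $w_i=0$ gives a valuation $v_\fa$ on the span of $\fa$.

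A valuation $w$ on a Lie subalgebra $\fl\subseteq\End(V)$ is \emph{admissible} if $w([x,y])\ge w(x)+w(y)$, and $w$ is bounded above by the operator valuation attached to some valuation on $V$.

We write $x*y=\log(\exp x\exp y)$. The term of degree $j$ of this series is $p^{-\lfloor(j-1)\eps\rfloor}$ times a Lie polynomial with $p$-integral coefficients \cite[Ch.~II, \S8]{Bou}. So for admissible $w$, the elements of $\fl\otimes\Cp$ with $w>\eps$ form a group under $*$, the matrix exponential is a homomorphism on this group, and
\begin{equation}\label{eq:bch}
w(x*y-x-y)\ge w(x)+w(y)-\eps .
\end{equation}

\begin{lemma}\label{lem:lie}
\phantom{~}
\begin{enumerate}
\item Let $p>n^2+1$ and let $P\subseteq\GL_n(\Z_p)$ be a closed pro-$p$ subgroup. Then $\fg=\log P$ is a $\Z_p$-Lie algebra, $P=\exp\fg$, and $\fg/p\fg$ is nilpotent.
\item If moreover $p>20n^3$, then $\fg\otimes\Q_p$ has an admissible valuation $w$ with $v_\fg+10\eps\le w\le v_\fg+10n^2\eps$.
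\item Let $y$ be an endomorphism of a $\Z_p$-lattice of rank $d<p-1$, nilpotent modulo $p$. Then $y^{j-1}/j!$ preserves the lattice for all $j\geq1$, and tends to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The group $P$ lies in a pro-$p$ Iwahori subgroup. Hence there is an operator valuation which is at least $1/n>\eps$ on $P-1$, and so on $\fg$. In particular $P$ is torsion-free. It has dimension less than $p$, so it is saturable and is a Lie lattice under Lazard's limit formulae \cite[Theorems A and B]{GK}. The matrix logarithm turns these formulae into sum and commutator. For $x\in\fg$ the eigenvalues of $\ad x$ have positive valuation, so $\fg/p\fg$ is nilpotent by Engel's theorem.

(ii) Lift a basis of $\fg/p\fg$ adapted to the lower central series. Give weight $10i\eps$ to a basis vector of depth $i$, where $1\le i\le n^2$. The bracket inequality holds on basis vectors because $20n^2\eps\le1$. All the weights are at most $1/n$, so $w$ is bounded by the operator valuation in (i).

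(iii) We have $y^d\equiv0\bmod p$, while the integer $v(j!)$ is at most $(j-1)\eps$.
\end{proof}

\subsection{Ramification}
Let $\pi$ be a uniformiser of $K$. Every character $\alpha:G_K\to k^\times$ has the form $\sigma\mapsto\sigma(\pi^\beta)/\pi^\beta$ for a unique $\beta=\beta(\alpha)\in\Z_{(p)}\cap(-\frac12,\frac12]$; see \cite[\S1]{Ser72}.

\begin{lemma}\label{lem:digit}
If $\alpha\ne1$, then $\beta(\alpha^{p^j})$ is a $p$-adic unit for some $j\ge0$.
\end{lemma}

\begin{proof}
Put $\beta_j=\beta(\alpha^{p^j})$. If no $\beta_j$ is a unit, then the integers $\beta_{j+1}-p\beta_j$ are divisible by $p$ and have absolute value less than $p$. Hence $\beta_j=p^j\beta_0$ for all $j$, which forces $\beta_0=0$.
\end{proof}

\begin{lemma}\label{lem:ax}
Let $\psi:G_L\to\Z/p^m\Z$ be a surjective character, cutting out $M/L$. Suppose that $x\in\Cp$ and $t\le m$ satisfy $v(\sigma x-x-\psi(\sigma))\ge t$ for all $\sigma\in G_L$. Then
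\[
\delta(M/L)\le m-t+2\eps+1/e_L .
\]
\end{lemma}

\begin{proof}
By Ax's theorem \cite{Ax} there is $y\in M$ with $v(x-y)\ge t-p/(p-1)^2\ge t-2\eps$. If $\psi(\gamma)=1$, then $\gamma y-y=1+z$ with $v(z)\ge t-2\eps$. Taking the trace to $L$ gives $\Tr z=-p^m$. On the other hand, $v(\Tr z)\ge v(z)+\delta(M/L)-1/e_L$.
\end{proof}

\section{Sen's method in a Lie lattice}\label{sec:descent}

Let $m\geq1$, with $m\ge2$ if $p=2$. We call a finite extension $F/K_m$ \emph{good of level $m$} if $F\cap K_\infty=K_m$ and $\delta(F/K_m)\le\eps$. For such a field, $\ell=p^{-m}\log\chi$ maps $G_F$ onto $\Z_p$. The main result of the section is the following.

\begin{proposition}\label{prop:descent}
Let $F$ be good of level $m$, let $w$ be admissible on $\fl$, and let $a\ge10\eps$. Suppose that $\rho(\sigma)=\exp y_\sigma$, with $y_\sigma\in\fl$ and $w(y_\sigma)\ge a$, for all $\sigma\in G_F$. Then there are $X\in\fl\otimes\Cp$ and $B\in\fl\otimes F$, with $w(X),w(B)\ge a-4\eps$, such that $\Phi=p^m\Theta$ satisfies
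\[
\Phi=\exp(\ad X)B\qquad\text{and}\qquad y_\sigma=(\ell(\sigma)\Phi)*X*(-\sigma X)\quad(\sigma\in G_F).
\]
In particular, $\Phi\in\fl\otimes\Cp$ and $w(\Phi)\ge a-4\eps$.
\end{proposition}

We first treat the linear problem. For a function $f$ on $G_F$, put $\partial f(\sigma,\sigma')=f(\sigma)+\sigma f(\sigma')-f(\sigma\sigma')$.

\begin{lemma}\label{lem:tate}
Let $F$ be good and let $f:G_F\to\Cp$ be continuous, with $v(f)\ge a$ and $v(\partial f)\ge b\ge a$. There are $c\in F$ and $x\in\Cp$, both of valuation at least $a-4\eps$, such that
\[
v\bigl(f(\sigma)-\ell(\sigma)c-(\sigma x-x)\bigr)\ge b-\eps\qquad(\sigma\in G_F).
\]
\end{lemma}

\begin{proof}
Let $F_\infty=FK_\infty$ and $H=G_{F_\infty}$, and fix $\gamma$ with $\ell(\gamma)=1$. For every open normal subgroup $H'\subseteq H$ there is an algebraic element $t$ fixed by $H'$, with $\sum_{h\in H/H'}h(t)=1$ and $v(t)\ge-\eps/2$ \cite[\S3.2, Proposition 9]{Tate}.

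Choose $H'$ such that $f$ is constant on its cosets up to terms of valuation at least $b$. Put $x_1=-\sum_h h(t)f(h)$, summing over coset representatives, and $f_1(\sigma)=f(\sigma)-(\sigma x_1-x_1)$. Then $v(x_1)\ge a-\eps/2$, and the bound on $\partial f$ gives $v(f_1)\ge b-\eps/2$ on $H$. Since $H$ is normal and $\partial f_1=\partial f$, the element $f_1(\gamma)$ is fixed by $H$ to the same precision. Approximate it by an algebraic element and average against a suitable $t$ once more. We obtain $y\in F_\infty$ with $v(f_1(\gamma)-y)\ge b-\eps$, and so $v(y)\ge a-\eps$.

We have $\cO_{K_\infty}=\cO_{K_m}\oplus\bigopl_{j>m}N_j$, where $N_j$ is spanned over $\cO_{K_{j-1}}$ by the $\zeta_{p^j}^i$ with $0<i<p$. Each $N_j$ is stable under $\gamma$, and $\gamma^{p^{j-m-1}}$ multiplies each of these generators by a primitive $p$-th root of unity. Hence $(\gamma-1)N_j\supseteq(\zeta_p-1)N_j$. Dual bases for the trace show that $\cO_{F_\infty}$ lies in $\mathfrak D^{-1}\otimes_{\cO_{K_m}}\cO_{K_\infty}$, where $\mathfrak D$ is the different of $F/K_m$. Scaling $y$ by an element of $F$ to make it integral costs at most $1/e_F\le\eps$. Therefore $y=c+(\gamma-1)x_2$, with $c\in F$ and $x_2\in F_\infty$ of valuation at least $v(y)-3\eps$.

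Put $x=x_1+x_2$. The set of $\sigma$ satisfying the required inequality is closed, is stable under products, and contains $H$ and $\gamma$. It is therefore all of $G_F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
We construct $X_i\in\fl\otimes\Cp$ and $B_i\in\fl\otimes F$, with $w\ge a-4\eps$, such that
\[
(-X_i)*y_\sigma*\sigma X_i=\ell(\sigma)B_i+f_i(\sigma),\qquad w(f_i)\ge a_i:=a+i\eps .
\]
Start from $X_0=B_0=0$. The left-hand side is a cocycle for the product $*$. When the cocycle relation is expanded, every non-zero bracket involves $f_i$, since multiples of $B_i$ commute. Thus $w(\partial f_i)\ge a_i+a-5\eps$.

Apply Lemma \ref{lem:tate} to each coordinate. It gives $c\in\fl\otimes F$ and $x\in\fl\otimes\Cp$, with $w\ge a_i-4\eps$, such that
\[
w\bigl(f_i(\sigma)-\ell(\sigma)c-\sigma x+x\bigr)\ge a_i+a-6\eps .
\]
Put $X_{i+1}=X_i*(-x)$ and $B_{i+1}=B_i+c$. By \eqref{eq:bch}, the new brackets have valuation at least $(a_i-4\eps)+(a-4\eps)-\eps\ge a_{i+1}$. This completes the induction.

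The sequences converge to elements $X$ and $B$ with $y_\sigma=X*(\ell(\sigma)B)*(-\sigma X)$. The description of $\Theta$ in \S\ref{sec:prelim}, with $N=\exp X$, gives $p^m\Theta=\exp(\ad X)B$. The proposition follows.
\end{proof}

\begin{lemma}\label{lem:good}
\phantom{~}
\begin{enumerate}
\item For odd $p$, every tame extension of $K_1$ is good of level $1$.
\item If $e_L\le p^N$ for an integer $N\geq1$, then $LK_m$ is good of level $m=4N+4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the formula for a tame different.

For (ii), put $F=LK_m$. The group $\chi(G_L)$ has index at most $p^N$ in $\Z_p^\times$, so it contains $1+p^m\Z_p$. Hence $F\cap K_\infty=K_m$. Let $G^t$ be the ramification groups of $G_{K_0}$ in the upper numbering. For every finite $M/K_0$ we have \cite[Lemma 2.1]{CG}
\[
\delta(M/K_0)=\int_{-1}^\infty\bigl(1-[G^t:G^t\cap G_M]^{-1}\bigr)\,dt .
\]
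Since $\delta(L/K_0)\le1+v(e_L)\le N+1$, the group $G^t$ fixes $L$ for $t>2N+1$. For these $t$ the integrands of $F$ and $K_m$ agree. For the other $t$ they differ by at most $[G^t:G^t\cap G_{K_m}]^{-1}\le p^{2N+1-m}$. Thus $\delta(F/K_m)\le(2N+2)p^{-2N-3}\le\eps$.
\end{proof}

\section{The Sen operator modulo $p$}\label{sec:modp}

\begin{proposition}\label{prop:modp}
Let $\Lambda$ be a stable lattice in a crystalline representation of $G_K$, with Sen operator $\Theta$. Suppose that its weights lie in an interval with integer endpoints which contains $0$ and has length $h\ge1$. Put $e=e_K$ and $\eta=1/e-h\eps$, and assume $p>10eh$.
\begin{enumerate}
\item Every character $\alpha$ occurring in $\Lambda\otimes k$ satisfies $|\beta(\alpha)|\le eh\eps$.
\item The matrix of $p\Theta$ in a basis of $\Lambda$ has valuation at least $\eta$.
\item Let $p\Lambda\subseteq\Lambda'\subseteq\Lambda$ be a stable lattice with $p\Theta(\Lambda)\subseteq\Lambda'_\cO$. Then wild inertia acts trivially on $\Lambda/\Lambda'$.
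\end{enumerate}
\end{proposition}

A Tate twist adds an integer to $\Theta$, which does not affect (ii) or (iii), and $\beta(\chi\bmod p)=e\eps$. We may therefore assume that the weights lie in $[-h,0]$, provided that in (i) we prove $-eh\eps\le\beta(\alpha)\le0$. In this section $n$ is the rank of $\Lambda$, and $V=\Lambda\otimes\Q_p$.

\subsection{Review of Breuil--Kisin modules}
As $p>e$, we can write $K=K_0(\pi)$ with $\pi^e=p$. Put $E(u)=u^e-p$. Choose a system $\pi^\flat$ of $p$-power roots of $\pi$, and let $G_\infty\subseteq G_K$ be its stabiliser. Embed $\fS=W[[u]]$ in $A_{\inf}=W(\cO^\flat)$ by $u\mapsto[\pi^\flat]$. Fontaine's map $\theta:A_{\inf}\to\cO$ identifies $\cO^\flat/u^e$ with $\cO/p$. We normalise $v(u)=1/e$ on $\cO^\flat$. The group $G_\infty$ is the absolute Galois group of $k((u))$, and it has the same tame quotient as $G_K$.

We use the following results of Kisin \cite[1.2.6, 1.3.15, 2.1.5, 2.1.15]{Kis} and Liu \cite[Theorem 3.2.2]{Liu}, written in a basis of $\Lambda$. There are matrices $\Pi\in M_n(A_{\inf})$ and $A\in M_n(\fS)$ with these properties.
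\begin{itemize}
\item We have $\varphi(\Pi)=\Pi A$ and $A^*:=E^hA^{-1}\in M_n(\fS)$. The columns of $\Pi$, as elements of $\Lambda\otimes A_{\inf}$, are fixed by $G_\infty$.
\item We have $\mathfrak t^h\Pi^{-1}\in M_n(A_{\inf})$, for an element $\mathfrak t$ whose images in $\cO$ and in $\cO^\flat$ both have valuation $\eps$.
\item The columns of $\Pi AY$ form a basis of $D_{\mathrm{cris}}(V)$. Here, with $A_0=A(0)$,
\[
Y=\lim_{j\to\infty}Y_j,\qquad Y_j=\varphi(A)\cdots\varphi^j(A)\,\bigl(\varphi(A_0)\cdots\varphi^j(A_0)\bigr)^{-1}.
\]
\end{itemize}
We also use Ozeki's theorem \cite[Theorem 1.2]{Oze}: if $eh<p-1$, then restriction to $G_\infty$ is fully faithful on quotients of lattices in crystalline representations with weights in $[-h,0]$.

\subsection{A formula for $\Theta$}
A prime on a matrix denotes $d/du$, and a bar denotes reduction modulo $p$. The equation $\varphi(\bar\Pi)=\bar\Pi\bar A$ shows that the entries of $\bar\Pi$ are separable over $k((u))$, so $\bar\Pi'$ is defined.

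\begin{lemma}\label{lem:formula}
The matrices $e\pi^{e-1}\Theta\,\theta(\Pi)$ and $u^e\bar\Pi'$ are integral, and they have the same image in $M_n(\cO/p)=M_n(\cO^\flat/u^e)$.
\end{lemma}

\begin{proof}
View $N=AY$ as a matrix over $K[[u-\pi]]\subseteq B_{\mathrm{dR}}^+$. Choose a basis $d_i$ of $D_{\mathrm{dR}}(V)$ adapted to the filtration, with $d_i$ of degree $k_i$. The vectors $(u-\pi)^{-k_i}d_i$ form a basis of $V\otimes B_{\mathrm{dR}}^+$, and their images in $V\otimes\Cp$ are eigenvectors of $\Theta$ with eigenvalues $-k_i$. The columns of $\Pi$ form another basis. Hence
\[
NQ_0=U\operatorname{diag}\bigl((u-\pi)^{k_i}\bigr),\qquad Q_0\in\GL_n(K),\quad U\in\GL_n(K[[u-\pi]]).
\]
So $N'N^{-1}$ has at most a simple pole at $\pi$, with residue $U(\pi)\operatorname{diag}(k_i)U(\pi)^{-1}$. If $S$ is the value of $EN'N^{-1}$ at $\pi$, then
\begin{equation}\label{eq:S}
e\pi^{e-1}\Theta\,\theta(\Pi)=-\theta(\Pi)S .
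\end{equation}

On the disc $v(u)\ge1/e$, the matrix $Y_j-Y_{j-1}$ has valuation at least $p^j/e-jh\ge9h$. Also $u^{ei}\in(E^{h+1},p^{i-h})$ for $i\geq h$. It follows that the image of $Y$ modulo $E^{h+1}$ lies in $1+pM_n(\fS/E^{h+1})$, and so the image of $Y'Y^{-1}$ modulo $E^h$ lies in $pM_n(\fS/E^h)$.

Now reduce the identity
\[
E^{h-1}\cdot EN'N^{-1}=A'A^*+AY'Y^{-1}A^*
\]
modulo $E^h$. It shows that $S\in M_n(\cO_K)$. Reducing further modulo $p$, we find that $u^e\bar A'\bar A^{-1}$ has entries in $k[[u]]$ and is congruent to $\bar S$ modulo $u^e$.

Finally, the entries of $\varphi(\bar\Pi)$ are $p$-th powers. Differentiating $\varphi(\bar\Pi)=\bar\Pi\bar A$ therefore gives $u^e\bar\Pi'=-\bar\Pi\cdot u^e\bar A'\bar A^{-1}$. Comparison with \eqref{eq:S} proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:modp}}
Part (ii) follows from Lemma \ref{lem:formula}, since $v(\theta(\Pi)^{-1})\ge-h\eps$.

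For a quotient $Q$ of $\Lambda/p\Lambda$, let $\fN\subseteq Q\otimes\cO^\flat$ be the $k[[u]]$-module spanned by the images of the columns of $\bar\Pi$. It is a lattice in $(Q\otimes k((u))^{\mathrm{sep}})^{G_\infty}$, and
\begin{equation}\label{eq:window}
\bar{\mathfrak t}^{\,h}(Q\otimes\cO^\flat)\subseteq\cO^\flat\fN\subseteq Q\otimes\cO^\flat .
\end{equation}

Suppose that $Q$ is irreducible. Then it is tame, and $Q\otimes k$ has a basis of eigenvectors $f_i$ with distinct characters $\alpha_i$. Let $b_i\in[0,1)$ be congruent to $-\beta(\alpha_i)$ modulo $\Z$. Then $\fN\subseteq\bigoplus k[[u]]u^{b_i}f_i$. As $v(\bar{\mathfrak t}^{\,h})<v(u)$, condition \eqref{eq:window} forces
\begin{equation}\label{eq:diag}
\fN=\bigoplus_ik[[u]]\,u^{b_i}f_i,\qquad0\le b_i\le eh\eps .
\end{equation}
Every irreducible subquotient of $\Lambda/p\Lambda$ is a quotient of a stable lattice, so (i) follows.

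Suppose that (iii) fails. Then $\Lambda/\Lambda'$ is not semisimple, so it has a subquotient which is a non-split extension of two irreducible modules. The hypothesis passes to pairs of lattices between $\Lambda'$ and $\Lambda$. We may thus assume that $Q=\Lambda/\Lambda'$ is itself such an extension $0\to Q_1\to Q\to Q_2\to0$. By Ozeki's theorem it does not split over $G_\infty$.

\subsubsection*{Step 1: the logarithmic derivative is integral}
Put $D=u\,d/du$. Choose the basis of $\Lambda$ so that $Q$ is given by the first $\dim Q$ coordinates modulo $p$. Let $\Pi_1$ and $(\Theta_{11}\ \Theta_{12})$ be the corresponding rows of $\Pi$ and $\Theta$. The hypothesis gives $v(\Theta_{11})\ge0$, and part (ii) for $\Lambda'$ gives $v(\Theta_{12})\ge\eta$.

Let $\Xi$ be a matrix over $\cO^\flat$ lifting $e\Theta_{11}$ modulo $p$. Lemma \ref{lem:formula} yields $v(D\bar\Pi_1-\Xi\bar\Pi_1)\ge\eta$. As $D$ maps $k[[u]]$ into $uk[[u]]$, we get $v(Dy-\Xi y)\ge\eta$ for all $y\in\fN$. Since $\eta\geq h\eps$, it follows from \eqref{eq:window} that $(DZ)Z^{-1}$ is integral for every matrix $Z$ whose columns form a basis of $\fN$.

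\subsubsection*{Step 2: extensions between distinct characters}
The image of $G_\infty$ in $\GL(Q)$ has the form $P_Q\rtimes\langle\tau\rangle$, where $P_Q\ne1$ is a $p$-group and $\tau$ has order prime to $p$. Choose a basis of $Q\otimes k$ of eigenvectors of $\tau$, consisting of a basis $(f_i)$ of $Q_1\otimes k$ and further vectors $(f_j)$. Write $\alpha_i$ and $\alpha_j$ for the corresponding characters of $Q_1\otimes k$ and $Q_2\otimes k$. For $g\in P_Q$, write
\[
gf_j=f_j+\sum_i\psi_{ij}(g)f_i .
\]

The intersection of $\fN$ with $Q_1\otimes\cO^\flat$, and its image in $Q_2\otimes\cO^\flat$, inherit \eqref{eq:window}. So both are given by \eqref{eq:diag}, and $\fN$ has a basis of the form
\[
u^{b_i}f_i,\qquad u^{b_j}\Bigl(f_j+\sum_i\xi_{ij}f_i\Bigr),\qquad\text{with }v(\xi_{ij})\ge-h\eps .
\]
For this basis, the off-diagonal entries of $(DZ)Z^{-1}$ are
\[
w_{ij}=D\xi_{ij}+(b_j-b_i)\xi_{ij}.
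\]
They are integral by Step 1.

Let $\sigma$ lie in the wild inertia subgroup of $G_\infty$. The invariance of $\fN$ gives $\sigma\xi_{ij}=\xi_{ij}-\psi_{ij}(\sigma)$, and so
\[
\sigma w_{ij}-w_{ij}=(b_i-b_j)\psi_{ij}(\sigma)\in k .
\]
The left-hand side has positive valuation, because $\sigma$ acts trivially on the residue field. Thus $\psi_{ij}\ne0$ implies that $\beta(\alpha_j/\alpha_i)=b_i-b_j$ is divisible by $p$.

Since $Q$ is defined over $\F_p$, the set of pairs $(\alpha_i,\alpha_j)$ with $\psi_{ij}\ne0$ is stable under raising to the $p$-th power. By Lemma \ref{lem:digit}, all these pairs have $\alpha_i=\alpha_j$.

\subsubsection*{Step 3: extensions between equal characters}
Take a non-zero matrix coefficient of $P_Q\to\operatorname{Hom}_{\F_p}(Q_2,Q_1)$. It is an $\F_p$-valued combination $\psi=\sum c_{ij}\psi_{ij}$ over pairs with $\alpha_i=\alpha_j$. Put $\xi=\sum c_{ij}\xi_{ij}$. If $\sigma\in G_\infty$ has image $g\tau^a$, with $g\in P_Q$, then $\sigma\xi=\xi-\psi(g)$. Hence $f=\xi^p-\xi$ lies in $k((u))$.

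The pole of $f$ has order at most $peh\eps<p$, and $Df=-D\xi=-\sum c_{ij}w_{ij}$ is integral. So $f$ has no pole. Then $\xi\in k[[u]]$ and $\psi=0$, a contradiction. \qed

\section{The image in the crystalline case}\label{sec:exact}

In Theorem \ref{intro:exact} we have $p>e$, so the field over which $V$ becomes crystalline is tame. Passing to it changes neither wild inertia nor $\Theta$. It therefore suffices to prove the following.

\begin{theorem}\label{thm:exact}
Let $\rho:G_K\to\GL(T)$ be crystalline of rank $n$, with weights in $[-r,r]$, where $r\geq1$. Put $e=e_K$ and suppose $p>50e(n^3+r)$. Then the image $P$ of wild inertia is $\exp(p\fh)$.
\end{theorem}

Write $G=\rho(G_K)=P\rtimes\langle\tau\rangle$, with $\tau$ of order prime to $p$, and put $\fg=\log P$. By Lemma \ref{lem:lie}(i), we must show that $\fg=p\fh$.

Let $F\supseteq K(\mu_p)$ be a tame extension with $\rho(G_F)=P$. It is good of level $1$. Apply Proposition \ref{prop:descent} with $a=10\eps$ and the valuation $w$ of Lemma \ref{lem:lie}(ii). We obtain $X$, $B$ and $\Phi=p\Theta$, each with $w\ge6\eps$. In particular each has $v_\fg\ge-\eps'$, where $\eps'=10n^2\eps$. The hypothesis on $p$ gives
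\begin{equation}\label{eq:small}
2\eps'+3\eps<\frac1{2e}.
\end{equation}

\subsection{An auxiliary representation}
We identify characters of $\langle\tau\rangle$ with tame characters of $G_K$. For $j\geq 0$, let $z_j$ be the endomorphism of $T\otimes W$ which acts on the $\alpha$-eigenspace of $\tau$ by $\beta(\alpha^{p^j})\in\Z_{(p)}$. The Frobenius of $W$ permutes the $z_j$. So their $W$-span is $\fs\otimes W$ for a submodule $\fs\subseteq\End(T)$, which commutes with $\tau$.

By Proposition \ref{prop:modp}(i), the characters occurring in $T\otimes W$ have $|\beta|<1/4$. Hence $\ad z_j$ acts on the $\alpha$-eigenspace of $\End(T)\otimes W$ as the scalar $\beta(\alpha^{p^j})$. Consequently $\ad\fs$ preserves $\fg$ and $\fh$, since both are stable under $\tau$. Lemma \ref{lem:lie}(iii), applied to the series for $\log\Ad(g)$ and for $\exp(\ad x)$, gives
\[
[\fg,\fh]\subseteq\fh\qquad\text{and}\qquad\Ad(g)z-z\in\fg\quad(g\in G,\ z\in\fs).
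\]

We can therefore let $G$ act on $\Lambda=\fg\oplus\fs$ by
\[
g(x,z)=\bigl(\Ad(g)(x+z)-z,\ z\bigr).
\]
The map $(x,z)\mapsto(x+z,z)$ embeds $\Lambda$ in the sum of $\End(V)$ and a trivial representation. Thus $\Lambda$ is crystalline with weights in $[-2r,2r]$, and its Sen operator is
\[
\Theta_\Lambda(x,z)=([\Theta,x+z],0).
\]
Proposition \ref{prop:modp} applies to $\Lambda$ with $h=4r$, and $\eta\ge1/(2e)$. Part (ii) reads
\begin{equation}\label{eq:bracket}
v_\fg([\Phi,y])\ge\frac1{2e}\qquad(y\in\fg+\fs).
\end{equation}

\subsection{The inclusion $p\fh\subseteq\fg$}
By \eqref{eq:bracket} we have $w([X,\Phi])\ge1/(2e)-\eps'$. Expanding $B=\exp(-\ad X)\Phi$ gives the same lower bound for $w(B-\Phi)$. Hence $v_\fg(B-\Phi)>0$, by \eqref{eq:small}.

Suppose that $\mu=v_\fg(\Phi)$ is negative. Then $\mu=v_\fg(B)$ lies in $v(F^\times)\subseteq\Z_{(p)}$, and $0<-e\mu\le e\eps'<1/2$. Let $\bar\Phi\in\fg\otimes k$ be the non-zero reduction of $\pi^{-e\mu}\Phi$. By \eqref{eq:equiv}, it is an eigenvector for $G_K$, with a character $\alpha$ satisfying $\beta(\alpha)=-e\mu\ne0$. Lemma \ref{lem:digit} provides $j$ with $[z_j,\bar\Phi]\ne0$. Then $v_\fg([z_j,\Phi])=\mu<0$, contrary to \eqref{eq:bracket}.

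Thus $p\Theta\in\fg_\cO$, which means that $p\fh\subseteq\fg$.

\subsection{The inclusion $\fg\subseteq p\fh$}
By Nakayama's lemma, it suffices to show that $\mathfrak q=\fg/(p\fh+p\fg)$ vanishes.

Consider the stable lattice $\Lambda'=(p\fh\oplus0)+p\Lambda$. Since $[\fh,\fg+\fs]\subseteq\fh$, we have $p\Theta_\Lambda(\Lambda)\subseteq\Lambda'_\cO$. By Proposition \ref{prop:modp}(iii), $g-1$ maps $\Lambda$ into $\Lambda'$ for every $g\in P$. The same then holds for $\log g$, by Lemma \ref{lem:lie}(iii) applied to $\Lambda'$. In other words,
\[
[\fg,\fg+\fs]\subseteq p\fh+p\fg .
\]
So $\mathfrak q$ is abelian, and every $z_j$ acts as zero on $\mathfrak q\otimes k$. By Lemma \ref{lem:digit}, $\tau$ acts trivially on $\mathfrak q$.

Suppose that $\mathfrak q\ne0$, and lift a non-zero linear form on $\mathfrak q$ to $\lambda:\fg\to\Z_p$. Then $v(\lambda(\Phi))\ge1$ and $\lambda([\fg,\fg])\subseteq p\Z_p$. The latter gives $v(\lambda([x,y]))\ge1+w(x)+w(y)-2\eps'$ on $\fg\otimes\Cp$. Applying this to each term of the Campbell--Hausdorff series, we find
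\[
v\bigl(\lambda(x*y-x-y)\bigr)\ge1-2\eps'\qquad\text{whenever }w(x),w(y)>\eps .
\]

This has two consequences. First, $g\tau^i\mapsto\lambda(\log g)\bmod p$ is a homomorphism on $G$, and so it defines a surjective character $\psi:G_K\to\Z/p\Z$. Second, the formula for $y_\sigma$ in Proposition \ref{prop:descent} shows that $x=-\lambda(X)$ satisfies
\[
v(\sigma x-x-\psi(\sigma))\ge1-2\eps'\qquad(\sigma\in G_F).
\]
Let $M/F$ be the extension of degree $p$ cut out by $\psi$. Lemma \ref{lem:ax} gives $\delta(M/F)\le2\eps'+3\eps$.

But $\psi$ is a character of $G_K$, where its ramification break is a positive integer. Since $F/K$ is tame, the break $i$ of $M/F$ is at least $e_F/e$. Therefore
\[
\delta(M/F)=\frac{(p-1)(i+1)}{p\,e_F}\ge\frac1{2e}.
\]
This contradicts \eqref{eq:small}, and proves Theorem \ref{thm:exact}. \qed

\begin{corollary}\label{cor:tame}
Assume the hypotheses of Theorem \ref{thm:exact}.
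\begin{enumerate}
\item For $m\geq1$, the image contains $1+p^m\End(T)$ if and only if every $\Z_p$-linear combination of the entries of $\Theta$, with some coefficient a unit, has valuation less than $m$.
\item The representation $T/pT$ is tame if and only if $\Theta\in\End(T)_\cO$. In that case the reduction $\bar\Theta\in\End(T)\otimes k$ commutes with $G$, and lies in the $k$-span of the image of $p^{-1}\fg$.
\end{enumerate}
\end{corollary}

\begin{proof}
The two conditions on the image say that $\fg\supseteq p^m\End(T)$ and $\fg\subseteq p\End(T)$ respectively. Now use $\fg=p\fh$ and the definition of $\fh$. The commutation follows from \eqref{eq:equiv}, as $G_K$ acts trivially on $k$.
\end{proof}

\begin{remark}
For a Lubin--Tate group of a tame extension of $\Q_p$, the lattice $\fh$ is the inverse different. So $p\fh$ is the maximal ideal, and $\exp(p\fh)$ is the group of principal units, as class field theory requires.

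The theorem does not extend to semistable representations. For the Tate curve with parameter $p$, the off-diagonal entry of $\Theta$ is, up to sign, the image in $\Cp$ of $\log([p^\flat]/p)/t$, where $t$ is the cyclotomic period. It has valuation $-1-\eps$, so $p\fh$ is not even contained in $\End(T)$.
\end{remark}

\section{The image of an arbitrary representation}\label{sec:uniform}

Put $\mathbf p=p$ if $p$ is odd and $\mathbf p=4$ if $p=2$. We extend the logarithm to $\GL(T)$ by $\log g=j^{-1}\log g^j$, for sufficiently divisible $j$. All implied constants are absolute and effective.

\begin{theorem}\label{thm:uniform}
Let $\rho:G_K\to\GL(T)$ be continuous of rank $n$, with image $G$, and put $\nu=n^4+\log e_K$. There is an integer $c=O(\nu)$ such that:
\begin{enumerate}
\item $p^c\fh$ is a Lie subalgebra of $\mathbf p\End(T)$, and $\exp(p^c\fh)$ is a normal subgroup of $G$;
\item $\log G\subseteq p^{-c}\fh$, and $[G:\exp(p^c\fh)]\le p^{3cn^2}$.
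\end{enumerate}
\end{theorem}

We need some standard facts on conductors. For a character $\psi$ of $G_L$ of $p$-power order, let $\mathfrak f(\psi)$ be the valuation of its conductor. For $\psi\neq0$, put $\sw(\psi)=\mathfrak f(\psi)-1/e_L$. Such a character is wildly ramified, so $\sw(\psi)\ge\mathfrak f(\psi)/2$.

\begin{lemma}\label{lem:cond}
\phantom{~}
\begin{enumerate}
\item If $M/L$ is an abelian $p$-extension, then the maximum of $\mathfrak f$ on its characters lies between $\delta(M/L)$ and $2\delta(M/L)$.
\item If $p\psi\ne0$, then $\sw(\psi)\ge\min\{p\sw(p\psi),\ \sw(p\psi)+1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the conductor--discriminant formula, $\delta(M/L)$ is the mean of $\mathfrak f$. If $M\neq L$, the characters on which $\mathfrak f$ is not maximal form a proper subgroup.

(ii) The character descends to a finite extension of $\Q_p$ of ramification index $e_L$. There the claim follows from local class field theory, because the $p$-th power of a unit of level $i$ has level at least $\min\{pi,\ i+e_L\}$.
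\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
(i) The elements of $G$ acting trivially on $T/\mathbf pT$ and on $\fh/\mathbf p\fh$ form a normal subgroup of index at most $p^{O(n^4)}$. It is a torsion-free pro-$p$ group of rank at most $n^2$. By \cite[Theorems 3.10 and 4.5]{DDMS}, it has a characteristic uniform subgroup $U$ of index at most $p^{O(n^4)}$.

Then $\fu=\log U$ is a Lie lattice, and $\exp(p^i\fu)$ is a normal subgroup of $G$, of index at most $p^{in^2}$ in $U$ \cite[Ch.~4]{DDMS}. The valuation $v_\fu$ is admissible. Since $U$ acts trivially on $\fh/\mathbf p\fh$, we also have $[\fu,\fh]\subseteq\fh$.

Let $L/K$ be the extension corresponding to $\exp(p^{25}\fu)$. By Lemma \ref{lem:good}, $F=LK_m$ is good for some $m=O(\nu)$. The extension $F/K$ is Galois, and $\log_pe_F=O(\nu)$. Put $\fw=p^{21}\fu$. Proposition \ref{prop:descent}, with $a=25$, gives $X$ and $\Phi=p^m\Theta$ in $\fw_\cO$. Hence $p^m\fh\subseteq\fw$. Together with $[\fu,\fh]\subseteq\fh$, this proves (i) for every $c\ge m$.

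(ii) Fix $i\ge0$, put $\fb_0=p^m\fh+p^i\fw$, and let $\fb_j=\fw\cap p^{-j}\fb_0$ for $j\geq0$. These open lattices increase to $\fw$, and they are stable under $G$ and $\ad\fu$. In the expansion of $x*(-y)$, every non-zero bracket can be written so as to involve $x-y$. Thus
\begin{equation}\label{eq:linear}
v_{\fb_j}\bigl(x*(-y)-(x-y)\bigr)\ge v_{\fb_j}(x-y)+20\qquad(x,y\in\fw_\cO).
\end{equation}

It follows that the $\sigma\in G_F$ with $y_\sigma\in\fb_j$ form an open normal subgroup. Let $L_j$ be its fixed field. For $j\geq 20$, the map $\sigma\mapsto y_\sigma$ embeds $\Gal(L_{j-20}/L_j)$ in the additive group $\fb_j/\fb_{j-20}$. Put $\delta_j=\delta(L_{j-1}/L_j)$.

\emph{Claim.} If $j\ge20$ and $\delta_j>0$, then $\delta_j\le1$, and $\delta_{j'}\ge p\delta_j$ for some $j'$ with $j-20<j'<j$.

By Lemma \ref{lem:cond}(i), some character $\psi_1$ of $\Gal(L_{j-1}/L_j)$ has $\mathfrak f(\psi_1)\ge\delta_j$. Extend it to $\fb_j/\fb_{j-1}$. The subgroup of $\fb_j/\fb_{j-20}$ killed by $p^{19}$ is $\fb_{j-1}/\fb_{j-20}$. We can therefore write $\psi_1=p^{19}\psi$ for a homomorphism
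\[
\psi:\fb_j/\fb_{j-20}\to\Z/p^{20}\Z .
\]
As a character of $G_{L_j}$, it is surjective. Lift it to $\lambda:\fb_j\to\Z_p$. Since $\Phi\in(\fb_0)_\cO$, we have $v(\lambda(\Phi))\ge20$.

Let $\sigma\in G_{L_j}$. The element $X*(-\sigma X)=(-\ell(\sigma)\Phi)*y_\sigma$ lies in $(\fb_j)_\cO$. By \eqref{eq:linear}, so does $X-\sigma X$, and
\[
y_\sigma\equiv\ell(\sigma)\Phi+X-\sigma X\mod p^{20}(\fb_j)_\cO .
\]
Thus Lemma \ref{lem:ax} applies to $\psi$, with $x=-\lambda(X)$ and $t=20$. The extension cut out by $\psi$ has different of valuation at most $3$, and so $\sw(\psi)\le6$.

Apply Lemma \ref{lem:cond}(ii) to the $19$ steps from $\psi_1$ to $\psi$. At most six of these steps can increase $\sw$ by $1$ or more, so at least thirteen multiply it by $p$ or more. With Lemma \ref{lem:cond}(i) for $L_{j-20}/L_j$, this gives
\[
\tfrac12p^{13}\delta_j\le\sw(\psi)\le\min\{6,\ 2(\delta_j+\dots+\delta_{j-19})\}.
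\]
The claim follows, as $p^{12}>80$.

Let $N\geq0$ be least with $L_N=F$. If $N>0$, then $\delta_N\ge1/(2e_F)$. Iterating the claim from $j=N$ shows that
\[
N\le N_0:=\lceil20(2+\log_p(2e_F))\rceil=O(\nu).
\]
Hence $\log\rho(G_F)\subseteq p^{-N_0}(p^m\fh+p^i\fw)$. As $N_0$ does not depend on $i$, we get $\log\rho(G_F)\subseteq p^{-N_0}\fh$.

Every $g\in G$ has $g^{[F:K]}\in\rho(G_F)$, so $\log G\subseteq p^{-c}\fh$ for some $c=O(\nu)$. Enlarge $c$ so that $c\ge m$ and $[G:U]\le p^c$. Then $\exp(p^c\fh)$ contains $\exp(p^{2c}\fu)$, which gives the bound on the index.
\end{proof}

\section{Application to formal groups and elliptic curves}\label{sec:app}

\subsection{One-dimensional formal groups}
Let $\mathcal G$ be a one-dimensional formal group of finite height $n$ over $\cO_K$. Put $T=T_p\mathcal G$ and $e=e_K$, and let $G$ be the Galois image. The representation is crystalline, and by \cite{Tate} the operator $\Theta$ is an idempotent of rank one.

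\begin{corollary}\label{cor:allp}
Let $p$ be any prime, and let $\mathfrak r$ be the $\Z_p$-span of the elements $g-1$ with $g\in G$ and $g\equiv1\bmod\mathbf p$. Then $G\supseteq1+p^{c'}\mathfrak r$ for some $c'=O(n(n^4+\log e))$.
\end{corollary}

\begin{proof}
Let $c\geq1$ be as in Theorem \ref{thm:uniform}. An idempotent of rank one satisfies
\[
2\Theta x=[\Theta,x]+[\Theta,[\Theta,x]]+2\Tr(\Theta x)\Theta .
\]
For $x\in\fh$ the right-hand side lies in $p^{-2c}\fh_\cO$. By \eqref{eq:minimal}, $\fh\cdot\fh\subseteq p^{-2c-1}\fh$. So $\fa=p^{2c+3}\fh$ satisfies $\fa\cdot\fa\subseteq p^2\fa$, and $1+\fa=\exp\fa\subseteq G$.

If $g\in G$ and $g\equiv1\bmod\mathbf p$, then $y=\mathbf p^{-1}\log g$ lies in $\End(T)\cap p^{-c-2}\fh$. By the Cayley--Hamilton theorem, $g-1$ is a $\Z_p$-combination of $y,\dots,y^n$. It therefore lies in $p^{-O(nc)}\fa$.
\end{proof}

\begin{theorem}\label{thm:formal}
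Suppose that $\mathcal G[p]$ is irreducible and $p>50e(n^3+1)$. Then $G$ has index $\gcd(e,p^n-1)$ in $\Z_p[G]^\times$. Moreover, $G$ contains $1+pO$, where $O\cong W(\F_{p^n})$ is the ring generated by a tame generator $\tau\in G$.
\end{theorem}

\begin{proof}
By irreducibility, all the non-zero $p$-torsion points have the same valuation $1/(p^n-1)$. So the image modulo $p$ is the group of $e$-th powers in $\F_{p^n}^\times$ \cite[\S1.9]{Ser72}. In particular it is tame, $O=\Z_p[\tau]\cong W(\F_{p^n})$, and $\fg\subseteq p\End(T)$.

Diagonalise $\tau$ over $W$. It acts on the matrix unit $E_{ij}$ by $\zeta^{e(p^i-p^j)}$, where $\zeta$ has order $p^n-1$ and $0\le i,j<n$. For $i\ne j$ these eigenvalues are distinct and different from $1$, because $p$ is large compared with $e$. Hence $\fg\otimes W$ is the direct sum of $(\fg\cap O)\otimes W$ and of submodules of the lines $pWE_{ij}$.

By Corollary \ref{cor:tame}(ii), $\bar\Theta$ commutes with $\tau$. It is therefore a primitive idempotent of $(O/pO)\otimes k$, and it lies in the $k$-span of $p^{-1}(\fg\cap O)$. This span is defined over $\F_p$, so it contains all the primitive idempotents. Thus $\fg\cap O=pO$.

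It follows that $\fg$ is an $O$-bimodule. It is also closed under products: a non-zero product of two off-diagonal matrix units is either their commutator or a diagonal matrix. So $R=O+\fg$ is a ring with radical $\fg$ and residue field $\F_{p^n}$. Since $R$ has rank at most $n^2$, we have $\fg^{n^2+1}\subseteq p\fg$, and hence $\exp\fg=1+\fg$. We conclude that $G=(1+\fg)\rtimes\langle\tau\rangle$ and $R=\Z_p[G]$, which gives the index.
\end{proof}

\subsection{Elliptic curves over number fields}

\begin{theorem}\label{thm:global}
Let $E$ be a non-CM elliptic curve over a number field having a place above $p$ of ramification index $e$, with $p>2700e$. Put $H=\operatorname{Im}\rho_{E,p^\infty}$, and suppose that its reduction $H(p)$ lies in $C_{ns}^+(p)$. Then there are a basis and an integer $n\ge1$ such that
\[
H=\{g\in\GL_2(\Z_p):\ g\bmod p^n\in C_{ns}^+(p^n)\ \text{ and }\ g\bmod p\in H(p)\}.
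\]
\end{theorem}

\begin{proof}
By \cite[\S2.2]{BFL}, at the given place $E$ has potentially good supersingular reduction and no canonical subgroup of order $p$. It acquires good reduction over a field $K$ with $e_K\le6e$. Inertia over $K$ acts on $E[p]$ through the $e_K$-th powers of $\F_{p^2}^\times$, hence irreducibly. By Theorem \ref{thm:formal}, $H$ contains $\tau$ and $1+pO$. The order of $\tau$ exceeds $2(p-1)$, so its reduction is a non-scalar element of $C_{ns}(p)$. Therefore $C_{ns}(p)=(O/pO)^\times$.

Write $M_2(\Z_p)=O\oplus O\iota$, with $\iota$ the non-trivial automorphism of $O$. On the second summand, $\Ad(\tau)$ is multiplication by $\tau/\iota(\tau)$. This element has norm $1$ and order greater than $2$, so it generates the ring $O$.

Let $H_1=H\cap(1+pM_2(\Z_p))$. The lattice $\log H_1$ is stable under $\tau$ and contains $pO$, and it is open by \cite{Ser72}. It must therefore be $pO\oplus p^nO\iota$ for some $n\ge1$. Thus
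\[
H_1=1+pO+p^nM_2(\Z_p).
\]

Every subgroup of $C_{ns}(p)$ is normal in $C_{ns}^+(p)$, so $H_1\langle\tau\rangle$ is normal in $H$. The complements of $H_1$ in this group are conjugate by the Schur--Zassenhaus theorem. Hence $H=H_1\cdot N_H(\langle\tau\rangle)$. The normaliser of $\langle\tau\rangle$ normalises the Cartan subgroup $O^\times$, and the theorem follows.
\end{proof}

\end{document}
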